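\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\Sc{{\mathcal S}}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}
\def\phe{\varphi}
\def\Op{{\rm Op}_N}
\def\im{{\rm Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[The hydrodynamic limit for the quantum Calogero gas]{The hydrodynamic limit for the quantum Calogero gas on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Euler scale dynamics of the quantum Calogero gas from the $N$--body Schr\"odinger equation, for every coupling constant, for all times, and in external potentials which need not be harmonic. The phase space density satisfies the Liouville equation up to an error $O(1/N)$ in operator norm, and it obeys Haldane's exclusion bound. For a gas prepared in a ground state, we obtain the isentropic Euler equations until waves break, and an alternate sum over characteristics afterwards. The proof consists in passing to the limit in an explicit resolvent formula, following G\'erard's treatment of the zero dispersion limit for the Benjamin--Ono equation. When the initial trap is harmonic, we also prove that the density fluctuations are Gaussian at all times, and we compute their variance.
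\end{abstract}

\maketitle

\section{Introduction}

Fix $g>0$. The quantum Calogero gas \cite{Ca71,Su71} consists of $N$ bosons on the line, governed by $i\hbar\partial_t\psi_N=H_N^V\psi_N$, where
\begin{equation}\label{H}
H_N^V=\sum_{j=1}^N\Big(-\frac{\hbar^2}{2}\partial_j^2+V(x_j)\Big)+\sum_{j<k}\frac{\hbar^2g(g-1)}{(x_j-x_k)^2}\ ,\qquad \hbar=\frac1N\ .
\end{equation}
We use the standard selfadjoint realization, recalled in section \ref{general}, in which wave functions behave like $|x_j-x_k|^g$ at collisions. The potential is assumed to be \emph{admissible}, meaning that $V(x)=\frac12\omega^2x^2+v(x)$ with $\omega\geq0$ and $v$ a real Schwartz function. Thus $V$ is an arbitrary smooth function on any prescribed bounded interval.

We are interested in the limit $N\to\infty$. The choice $\hbar=1/N$ is the Euler scaling: in the variables $Nx_j$, $Nt$, the Planck constant, the coupling and the density are all of order one, and the potential is slowly varying. In particular, the interaction is not weak. At zero temperature, one expects the density $\rho$ and the current $j$ to satisfy the isentropic Euler equations
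\begin{equation}\label{euler}
\partial_t\rho+\partial_xj=0\ ,\qquad \partial_tj+\partial_x\Big(\frac{j^2}{\rho}+\frac{\pi^2g^2}{3}\rho^3\Big)=-\rho V'\ .
\end{equation}
Solutions of \eqref{euler} generally break in finite time. Hence there are two problems: to derive \eqref{euler} from \eqref{H}, and to find what replaces it after breaking.

The Euler equations were derived from quantum dynamics at fixed density and coupling by Nachtergaele and Yau \cite{NY03}, for fermions, as long as the solution is smooth, and under unproved assumptions including ergodicity. For integrable systems, the expected answer is generalized hydrodynamics \cite{CDY16,BCDF16}, whose zero temperature version is described in \cite{DDKY17}. It has been proved for a few classical models, among which hard rods \cite{BDS83} and, very recently, the Toda lattice at small density \cite{AN26}. The obstacles to a derivation for interacting quantum systems are discussed by Doyon and H\"ubner \cite{DH}.

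The Calogero gas has been much studied in physics. Abanov, Bettelheim and Wiegmann \cite{AW05,BAW06,ABW09} related it to the Benjamin--Ono equation and studied its quantum shock waves. Bulchandani, Kulkarni, Moore and Cao \cite{BKMC21} argued that its kinetic theory reduces to that of free particles, and they checked numerically, in the classical case, that this persists in anharmonic traps which break integrability. A microscopically exact transport equation for the quantum model is the subject of a recent paper of Bulchandani and Essler \cite{BE26}. We know of no earlier proof of the hydrodynamic limit in a general potential, apart from the free fermion case $g=1$.

Our approach comes from G\'erard's paper \cite{G23} on the zero dispersion limit of the Benjamin--Ono equation. There the solution is written as a matrix element of a resolvent, in which time appears linearly. The limit is taken in this resolvent, with no need to describe the oscillations, and the limiting matrix element is computed to be an alternate sum over characteristics. We apply the same strategy to the quantum formula \eqref{explicit} below. This formula is a direct consequence of the well known exchange operator formalism \cite{Du89,Po92}, and we claim no novelty for it. The main additional ingredient is Lemma \ref{order}, which allows us to leave the integrable case.

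\subsection{Statement of the results}
We define the phase space density by time of flight. Set $U_N^V(t)={\rm e}^{-itH_N^V/\hbar}$ and, for $\zeta=(a,b)\in\R^2$ with $a\neq0$,
$$F_N(\zeta)=U_N^0(b/a)^*\Big(\frac1N\sum_{j=1}^N{\rm e}^{iax_j}\Big)U_N^0(b/a)\ .$$
We shall see that $F_N$ has a strongly continuous extension to $\R^2$. Let $e_\zeta(x,p)={\rm e}^{i(ax+bp)}$. We normalize Fourier transforms by $\phe=\int\hat\phe(\zeta)e_\zeta\,d\zeta$, and similarly in one variable. If $\hat\phe\in L^1(\R^2)$, we set
$$\Op(\phe)=\int_{\R^2}\hat\phe(\zeta)F_N(\zeta)\,d\zeta\ .$$
For noninteracting particles, this would be the Weyl quantization of $\phe$, averaged over the particles. Finally, let $\Phi_t$ be the flow of $\dot x=p$, $\dot p=-V'(x)$. The first theorem holds in operator norm, so it requires nothing about the state of the gas.

\begin{theorem}\label{main}
Let $g>0$, let $V$ be admissible, and let $\phe\in\Sc(\R^2)$.
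\begin{enumerate}
\item For every $T>0$, there is $C>0$ such that, for all $N$ and all $|t|\leq T$,
$$\Vert U_N^V(t)^*\,\Op(\phe)\,U_N^V(t)-\Op(\phe\circ\Phi_t)\Vert\leq\frac CN\ .$$
\item If $\phe\geq0$, there is a sequence $\e_N\to0$ such that
$$-\e_N\leq\Op(\phe)\leq\frac1{2\pi g}\int_{\R^2}\phe+\e_N\ .$$
\end{enumerate}
\end{theorem}

We say that a sequence of unit vectors $\psi_N$ has \emph{bounded energy} if $\la\psi_N,H_N^{x^2/2}\psi_N\ra=O(N)$. Given a probability density $f$ on $\R^2$, such a sequence has \emph{mean profile} $f$ if $\la\psi_N,F_N(\zeta)\psi_N\ra\to\int e_\zeta f$ for every $\zeta$. It has \emph{profile} $f$ if the corresponding law of large numbers holds,
$$\forall\zeta\in\R^2\ ,\qquad\Big\Vert F_N(\zeta)\psi_N-\Big(\int e_\zeta f\Big)\psi_N\Big\Vert\to0\ .$$
The empirical measure and the current are
$$\nu_N=\frac1N\sum_{j}\delta_{x_j}\ ,\qquad J_N(h)=\frac{\hbar}{iN}\sum_j\Big(h(x_j)\partial_j+\frac12h'(x_j)\Big)\ .$$

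\begin{corollary}\label{hydro}
Every sequence $\psi_N$ of bounded energy has a subsequence with a mean profile $f_0$, and
\begin{equation}\label{pauli}
0\leq f_0\leq\frac1{2\pi g}\ .
\end{equation}
Along this subsequence, for every $t\in\R$, $\psi_N(t)=U_N^V(t)\psi_N$ has mean profile $f_t=f_0\circ\Phi_{-t}$. For $h\in\Sc(\R)$, the expectations of $\int h\,d\nu_N$ and of $J_N(h)$ in $\psi_N(t)$ tend to $\int h\rho\,dx$ and $\int hj\,dx$, where
$$\rho(t,x)=\int_\R f_t(x,p)\,dp\ ,\qquad j(t,x)=\int_\R pf_t(x,p)\,dp\ .$$
If $\psi_N$ has profile $f_0$, then $\psi_N(t)$ has profile $f_t$, and $\nu_N$ converges weakly to $\rho(t,x)\,dx$ in probability under $|\psi_N(t)|^2$.
\end{corollary}

Next we let the gas start from a ground state, on which a velocity field is imprinted. Let $V_0$ be an admissible potential with $\omega>0$, let $\Omega_N$ be a normalized ground state of $H_N^{V_0}$, and let $\theta\in\Sc(\R)$ be real. We set $u_0=\theta'$ and
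\begin{equation}\label{data}
\psi_N(t)=U_N^V(t)\,{\rm e}^{i\sum_j\theta(x_j)/\hbar}\,\Omega_N\ ,\qquad
\Sigma=\Big\{\frac{(p-u_0(x))^2}2+V_0(x)<\mu\Big\}\ ,
\end{equation}
where $\mu$ is chosen so that $\Sigma$ has area $2\pi g$.

\begin{theorem}\label{ground}
For every $t\in\R$, the sequence \eqref{data} has profile $(2\pi g)^{-1}{\bf 1}_{\Phi_t(\Sigma)}$. Suppose in addition that $\mu$ is a regular value of $V_0$. Then, for $x$ outside a compact negligible set $K_t$, the curve $\Phi_t(\partial\Sigma)$ has an even number $2\ell(t,x)$ of points above $x$, with ordinates $p_1<\dots<p_{2\ell}$, and
\begin{equation}\label{somalt}
\rho(t,x)=\frac1{2\pi g}\sum_{k=1}^{2\ell}(-1)^kp_k\ ,\qquad j(t,x)=\frac1{4\pi g}\sum_{k=1}^{2\ell}(-1)^kp_k^2\ .
\end{equation}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item Corollary \ref{hydro} proves the kinetic equation $\partial_tf+p\partial_xf-V'\partial_pf=0$ proposed in \cite{BKMC21}. Inequality \eqref{pauli} is Haldane's fractional exclusion principle \cite{Ha91}. The initial density
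$$\rho_0=\frac1{\pi g}\sqrt{2(\mu-V_0)_+}$$
is the Thomas--Fermi density of \cite{SB95}.
\item Suppose $V=0$ and set $v_\pm=u_0\pm\pi g\rho_0$. If $ZD$ denotes the zero dispersion limit of the Benjamin--Ono equation, normalized as in \cite{G23}, then
\begin{equation}\label{ZD}
2\pi g\,\rho(t)=ZD[v_+](t/2)-ZD[v_-](t/2)\ .
\end{equation}
Each term is given by Brenier's transport--collapse formula \cite{Br84}.
\item Theorem \ref{main} applies to mixed states as well, and by composition to potentials which are piecewise constant in time. However, we do not compute the initial profile of Gibbs states at positive temperature.
\end{enumerate}

Theorem \ref{ground} determines exactly when the Euler equations are valid.

\begin{corollary}\label{coreuler}
Assume that $\mu$ is a regular value of $V_0$, and let $I$ be an open interval. The pair \eqref{somalt} is a weak solution of \eqref{euler} on $I\times\R$ if and only if $\ell\leq1$ almost everywhere on $I\times\R$. This is the case for some interval $I$ containing $0$.
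\end{corollary}

In particular, once the curve has folded, the limit is not an entropy solution of \eqref{euler}. Our last result concerns fluctuations. Notice that the sum below is not normalized.

\begin{theorem}\label{clt}
In \eqref{data}, take $V_0(x)=x^2/2$, with $V$ and $\theta$ arbitrary. Let $t\in\R$, and let $\gamma_t(\vartheta)$ be the abscissa of the point
$$\Phi_t\Big(\sqrt{2g}\cos\vartheta\ ,\ u_0(\sqrt{2g}\cos\vartheta)-\sqrt{2g}\sin\vartheta\Big)\ .$$
For every real $h\in\Sc(\R)$, the law of $\sum_jh(x_j)-\E\sum_jh(x_j)$ under $|\psi_N(t)|^2$ converges to the centered Gaussian law of variance
$$\varsigma^2=\frac1g\sum_{n=1}^\infty n|c_n|^2\ ,\qquad c_n=\frac1{2\pi}\int_0^{2\pi}h(\gamma_t(\vartheta))\,{\rm e}^{-in\vartheta}\,d\vartheta\ .$$
\end{theorem}

Thus the fluctuations form a free field carried by the moving curve $\Phi_t(\partial\Sigma)$, before and after it folds. This is, for the Calogero gas, the picture put forward in \cite{RCDD20} under the name of quantum generalized hydrodynamics. At $t=0$ one recovers Johansson's theorem \cite{Jo98} for the Gaussian $\beta$--ensemble with $\beta=2g$. For free fermions at equilibrium, see \cite{DL}.

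\subsection{Structure of the paper}
Section \ref{general} introduces the two operators $X,P$ on which everything rests, and contains the proofs of Theorem \ref{main} and of Corollary \ref{hydro}. In section \ref{rest}, we pass to the limit in the resolvent formula for a ground state, and we solve the resulting singular integral equation. Theorem \ref{ground}, Corollary \ref{coreuler} and formula \eqref{ZD} are deduced in section \ref{after}. Section \ref{fluct} is devoted to Theorem \ref{clt}. Constants $C$ never depend on $N$, and scalar products are linear in the second argument.

\section{Proof of Theorem \ref{main} and of the hydrodynamic limit}\label{general}

\subsection{The explicit formula}
We divide wave functions by $\prod_{j<k}|x_j-x_k|^g$ and work in
$$\mathcal L=L^2\Big(\R^N,\prod_{j<k}|x_j-x_k|^{2g}\,dx\Big)\ .$$
The physical space $\mathcal H$ is the subspace of symmetric functions. Let $s_{jk}$ exchange $x_j$ and $x_k$. The Dunkl operators
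$$p_j=-i\hbar\Big(\partial_j+g\sum_{k\neq j}\frac{1-s_{jk}}{x_j-x_k}\Big)$$
act on $\Sc=\Sc(\R^N)$. We use the following two known facts.
\begin{itemize}
\item \cite{Du89,dJ93} There is a unitary operator $\mathcal F$ on $\mathcal L$, which commutes with permutations and is a homeomorphism of $\Sc$, such that $\mathcal Fp_j=x_j\mathcal F$ and $\mathcal Fx_j=-p_j\mathcal F$. In particular, the $p_j$ are commuting selfadjoint operators with core $\Sc$.
\item \cite{Ro98} For $\omega>0$, the operator $\frac12\sum_j(p_j^2+\omega^2x_j^2)$ has an orthonormal basis of eigenvectors in $\Sc$. Its eigenvalues are $E_N+n\hbar\omega$, $n=0,1,\dots$, with finite multiplicities. The lowest one is simple, with eigenvector ${\rm e}^{-\omega|x|^2/2\hbar}$.
\end{itemize}
The realization of \eqref{H} that we use is the restriction to $\mathcal H$ of $\sum_j(\frac12p_j^2+V(x_j))$. We denote by $\mathcal D$ the intersection of the domains of all the $x_j$ and $p_j$. It is the form domain of the harmonic oscillator, and $\Sc$ is dense in it. The identities below are first checked on $\Sc$, then extended by density.

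A direct calculation gives, for $j\neq k$ and for a smooth symmetric function $Q$,
$$[x_j,p_k]=-i\hbar gs_{jk}\ ,\quad[x_j,p_j]=i\hbar\Big(1+g\sum_{l\neq j}s_{jl}\Big)\ ,\quad[p_j,Q]=-i\hbar\partial_jQ\ .$$
By the last identity and its image under $\mathcal F$, the unitary operators ${\rm e}^{i\alpha|x|^2/2\hbar}$ and ${\rm e}^{i\alpha|p|^2/2\hbar}$, which preserve $\Sc$, act on every pair $(x_j,p_j)$ by the usual linear shears. Hence, for fixed $\zeta=(a,b)$, the operators $A_j(\zeta)=ax_j+bp_j$ are commuting selfadjoint operators with core $\Sc$, and their exponentials preserve $\Sc$. Writing $(a,b)\wedge(a',b')=ab'-ba'$, we obtain in the same way, for $k$ smooth with bounded derivatives,
\begin{equation}\label{leibniz}
\Big[A_1(\eta),\sum_jk(A_j(\zeta))\Big]=i\hbar\,(\eta\wedge\zeta)\,k'(A_1(\zeta))\ .
\end{equation}

Let $\mathcal K\subset\mathcal L$ consist of the functions which are symmetric in $x_2,\dots,x_N$. On $\mathcal K$ we set $X=x_1$, $P=p_1$ and $A(\zeta)=aX+bP$. The orthogonal projector from $\mathcal K$ onto $\mathcal H$ is $\Pi=\frac1N(1+\sum_{k\geq2}s_{1k})$. Since $\hbar N=1$, we get
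\begin{equation}\label{comm}
[X,P]=i\Gamma\ ,\qquad\Gamma=g\Pi+\hbar(1-g)\ .
\end{equation}
This is the quantum form of the rank one condition of \cite{KKS78}. It implies
\begin{equation}\label{bound}
\Vert A(\eta){\rm e}^{iA(\zeta)}\psi\Vert\leq\Vert A(\eta)\psi\Vert+C|\eta||\zeta|\,\Vert\psi\Vert\ .
\end{equation}
For a unit vector $\psi\in\mathcal H\cap\mathcal D$, we have $\la\psi,H_N^{x^2/2}\psi\ra=\frac N2(\Vert X\psi\Vert^2+\Vert P\psi\Vert^2)$. Moreover, compressing by $\Pi$ amounts to averaging over the particles. Since $U_N^0(t)$ transforms $x_j$ into $x_j+tp_j$, we have, on $\mathcal H$,
\begin{equation}\label{explicit}
\begin{gathered}
U_N^0(t)^*\Big(\frac1N\sum_j\frac1{x_j-z}\Big)U_N^0(t)=\Pi\,(X+tP-z)^{-1}\,\Pi\ ,\\
F_N(\zeta)=\frac1N\sum_j{\rm e}^{iA_j(\zeta)}=\Pi\,{\rm e}^{iA(\zeta)}\,\Pi\ .
\end{gathered}
\end{equation}

We shall prove Theorem \ref{main} and Corollary \ref{hydro} for every \emph{elementary Hamiltonian} $\mathsf h=q+v(x)$, where $v\in\Sc(\R)$ is real and $q$ is either $\frac12(p^2+\omega^2x^2)$ or $0$. The case $q=0$ accounts for the phase factor in \eqref{data}. Let $H=\sum_j\mathsf h(x_j,p_j)$ and $U(t)={\rm e}^{-itH/\hbar}$, and let $\Phi_t$ and $L_t$ be the flows of $\mathsf h$ and $q$.

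If $v=0$, then $U(t)$ preserves $\Sc$ and acts on each $(x_j,p_j)$ by $L_t$. Indeed, for small $t$ it is a product of at most three of the above shears, by the same formula as for $g=0$, as one sees by differentiating this product on $\Sc$. In general, $\sum_jv(x_j)$ is bounded on $\mathcal L$ and on $\mathcal D$, so $U(t)$ preserves $\mathcal D$. By \eqref{leibniz}, the pair $Z(t)=(X(t),P(t))=U(t)^*(X,P)U(t)$ satisfies
\begin{equation}\label{duhamel}
Z(t)=L_tZ(0)-\int_0^tL_{t-s}\big(0,v'(X(s))\big)\,ds\ .
\end{equation}
In particular, $U(t)$ preserves sequences of bounded energy.

\subsection{The transport property}
The commutator \eqref{comm} is not small, so the order of the factors matters in a product of functions of $X$ and $P$. Nevertheless, the two orderings that we need agree after compression.

\begin{lemma}\label{order}
For all $\zeta,\eta\in\R^2$,
$$\Big\Vert\int_0^1\Pi\,{\rm e}^{isA(\zeta)}{\rm e}^{iA(\eta)}{\rm e}^{i(1-s)A(\zeta)}\,\Pi\,ds-F_N(\zeta+\eta)\Big\Vert\leq C\hbar\,|\zeta\wedge\eta|\ .$$
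\end{lemma}
\begin{proof}
Let $\sigma=\zeta\wedge\eta$ and $B=A(\eta)$. For $\tau\in[0,1]$, set $A=A(\zeta+(1-\tau)\eta)$, $E={\rm e}^{i\tau B}$ and
$$I(\tau)=\int_0^1\Pi\,{\rm e}^{isA}E\,{\rm e}^{i(1-s)A}\,\Pi\,ds\ .$$
We have to estimate $I(1)-I(0)$. Given an operator $Y$, define
$$M_{s,u}(Y)=\begin{cases}\Pi\,{\rm e}^{iuA}\,Y\,{\rm e}^{i(s-u)A}E\,{\rm e}^{i(1-s)A}\,\Pi&{\rm if}\ u<s\ ,\\
\Pi\,{\rm e}^{isA}E\,{\rm e}^{i(u-s)A}\,Y\,{\rm e}^{i(1-u)A}\,\Pi&{\rm if}\ u>s\ .\end{cases}$$
Since $B$ commutes with $E$, $M_{s,u}(B)$ is continuous across $u=s$. Duhamel's formula, which is justified by \eqref{bound}, gives
$$I'(\tau)=i\int_0^1\!\!\int_0^1\big(M_{s,s}(B)-M_{s,u}(B)\big)\,du\,ds\ .$$
Now $i[A,B]=-\sigma\Gamma$, so $\partial_uM_{s,u}(B)=-\sigma M_{s,u}(\Gamma)$. Integrating by parts in $u$,
$$I'(\tau)=-i\sigma\Big(\iint_{u<s}u\,M_{s,u}(\Gamma)\,du\,ds-\iint_{u>s}(1-u)\,M_{s,u}(\Gamma)\,du\,ds\Big)\ .$$
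The scalar part of $\Gamma$ contributes $O(\hbar|\sigma|)$. The part $g\Pi$ cuts each product into two factors. We set $(r_0,r_1,r_2)=(u,s-u,1-s)$ in the first integral and $(r_0,r_1,r_2)=(1-u,s,u-s)$ in the second one, and we find the contribution
$$-ig\sigma\int_{r_k\geq0,\ r_0+r_1+r_2=1}r_0\,\big[\Pi{\rm e}^{ir_0A}\Pi\ ,\ \Pi{\rm e}^{ir_1A}E\,{\rm e}^{ir_2A}\Pi\big]\,dr_0\,dr_1\ .$$
Here $\Pi{\rm e}^{ir_0A}\Pi=Q\Pi$, where $Q=\frac1N\sum_j{\rm e}^{ir_0A_j}$ commutes with $\Pi$ and with $A$. By \eqref{leibniz}, $\Vert[Q,E]\Vert\leq\Vert[Q,B]\Vert\leq\hbar^2|\sigma|$. Therefore
$$\Vert I(1)-I(0)\Vert\leq C(\hbar|\sigma|+\hbar^2\sigma^2)\ .$$
This proves the lemma if $\hbar|\sigma|\leq1$. Otherwise we use the trivial bound $2$.
\end{proof}

Let us prove property (1). Write $\{\alpha,\beta\}=\partial_p\alpha\,\partial_x\beta-\partial_x\alpha\,\partial_p\beta$. The group generated by $H_q=\sum_jq(x_j,p_j)$ conjugates $\Op(\phe)$ to $\Op(\phe\circ L_t)$. Hence $\Op(\phe)$ preserves the domain of $H_q$, which is the domain of $H$, and $\frac i\hbar[H_q,\Op(\phe)]=\Op(\{q,\phe\})$. On the other hand, by \eqref{leibniz},
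$$\frac i\hbar\Big[\sum_jv(x_j),{\rm e}^{iA(\zeta)}\Big]=-ib\int_0^1{\rm e}^{isA(\zeta)}\,v'(X)\,{\rm e}^{i(1-s)A(\zeta)}\,ds\ .$$
We expand $v'$ as a Fourier integral and apply Lemma \ref{order} with $\eta=(\xi,0)$. This gives
$$\Big\Vert\frac i\hbar[H,\Op(\phe)]-\Op(\{\mathsf h,\phe\})\Big\Vert\leq C\hbar\int_\R|\xi\,\widehat{v'}(\xi)|\,d\xi\int_{\R^2}b^2|\hat\phe(\zeta)|\,d\zeta\ .$$
All the derivatives of $\Phi_t$ are bounded, locally uniformly in $t$. Thus $\phe_s=\phe\circ\Phi_{t-s}$ is a smooth curve in $\Sc(\R^2)$, with $\partial_s\phe_s=-\{\mathsf h,\phe_s\}$. The derivative of $U(s)^*\Op(\phe_s)U(s)$ is therefore $O(\hbar)$, and (1) follows by integrating from $0$ to $t$.

\subsection{The exclusion principle}
To prove (2), we adapt the determining function of Pincus \cite{Pi68}. From this point of view, $2\pi gf$ plays the role of the principal function of the pair $(X,P)$, and Lemma \ref{order} replaces the trace formula of Helton and Howe \cite{HH73}.

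We call \emph{word} a sequence of operators $M=\int{\rm e}^{iA(\zeta_1)}\cdots{\rm e}^{iA(\zeta_n)}\,d\lambda$, where $\lambda$ is a finite complex measure on $\R^{2n}$, independent of $N$. Then $\Pi M\Pi=\frac1N\sum_jM_j$ on $\mathcal H$, where $M_j$ is obtained by replacing $A$ with $A_j$. For $j\neq k$, we have $\Vert[{\rm e}^{iA_j(\zeta)},{\rm e}^{iA_k(\eta)}]\Vert\leq g\hbar|\zeta\wedge\eta|$. Consequently, $\Vert[\Pi M\Pi,\Pi M'\Pi]\Vert\to0$ for any two words. In the $C^*$--algebra of bounded sequences of operators modulo null sequences, the compressed words thus generate a commutative unital $C^*$--algebra.

Fix a character of this algebra. Denote by $\la M\ra$ its value on $\Pi M\Pi$, and by $m(\phe)$ its value on $\Op(\phe)$. Then $|m(\phe)|\leq\Vert\hat\phe\Vert_{L^1}$, and $m(\phe)$ is real if $\phe$ is real. It suffices to show that $m(\phe)\in[0,(2\pi g)^{-1}\int\phe]$ for every Schwartz function $\phe\geq0$ and every character. Indeed, if $d$ is the distance to this interval, the functional calculus then gives $\Vert d(\Op(\phe))\Vert\to0$.

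Let $\im z>0$ and $w,w'\in\C\setminus\R$. The resolvents
$$R=(X-z)^{-1}\ ,\quad S=(P-w)^{-1}\ ,\quad S'=(P-w')^{-1}$$
are words. If $\im w>0$, then $S=i\int_0^\infty{\rm e}^{-it(P-w)}dt$, so that
$$SRS=-\int_0^\infty t\,{\rm e}^{itw}\int_0^1{\rm e}^{-istP}R\,{\rm e}^{-i(1-s)tP}\,ds\,dt\ ,$$
and there is a similar formula if $\im w<0$. Lemma \ref{order} therefore yields
\begin{equation}\label{SRS}
\la SRS\ra=m\Big(\frac1{(x-z)(p-w)^2}\Big)\ .
\end{equation}
By \eqref{comm}, $RS-SR=ig\,RS\,\Pi\,SR+O(\hbar)$, and likewise with $S'$. Together with $(w-w')S'S=S-S'$, this gives
\begin{align*}
\partial_w\big((w-w')S'RS\big)&=SRS+ig(w-w')\,S'RS\,\Pi\,SRS+O(\hbar)\ ,\\
\partial_{w'}\big((w-w')S'RS\big)&=-S'RS'-ig(w-w')\,S'RS'\,\Pi\,S'RS+O(\hbar)\ .
\end{align*}
Hence $\Delta(w,w')=1+ig(w-w')\la S'RS\ra$ satisfies
$$\partial_w\Delta=ig\la SRS\ra\Delta\ ,\qquad\partial_{w'}\Delta=-ig\la S'RS'\ra\Delta\ .$$
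We take $w'=\overline w$ and let $y=\im w$ vary in $]0,+\infty[$. Since $\Delta\to1$ as $y\to+\infty$, we can integrate these equations by means of \eqref{SRS}, and we get
$$1-2gy\,\la S^*RS\ra=\exp\Big(-2g\,m\Big(\frac1{x-z}\,\im\frac1{p-w}\Big)\Big)\ .$$
The left hand side has a nonpositive imaginary part. The exponent is continuous in $y$ and tends to $0$ at infinity, so its imaginary part stays in $[-\pi,0]$. In other words,
$$0\leq m\Big(\frac1\pi\im\frac1{x-z}\cdot\frac1\pi\im\frac1{p-w}\Big)\leq\frac1{2\pi g}\ .$$
This is the desired inequality for a product of two Poisson kernels. By superposition, it holds for the convolution $\phe_\e$ of $\phe\geq0$ with the product of two Poisson kernels of width $\e$. Since $\hat\phe_\e\to\hat\phe$ in $L^1$, Theorem \ref{main} is proved.

\subsection{Proof of Corollary \ref{hydro}}
For a sequence of bounded energy, \eqref{bound} and Duhamel's formula give
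\begin{equation}\label{equi}
\Vert(F_N(\zeta+\eta)-F_N(\zeta))\psi_N\Vert\leq C|\eta|(1+|\zeta|)\ .
\end{equation}
So a subsequence of $\la\psi_N,F_N(\zeta)\psi_N\ra$ converges locally uniformly to a bounded continuous function, equal to $1$ at the origin. By property (2), the distribution $\phe\mapsto\lim\la\psi_N,\Op(\phe)\psi_N\ra$ is a function $f_0$ satisfying \eqref{pauli}. Testing on wide Gaussians shows that $\int f_0=1$.

Furthermore, in the definitions of a profile and of a mean profile, it is equivalent to use $\Op(\phe)$ and $\int\phe f$ for all $\phe\in\Sc(\R^2)$, instead of $F_N(\zeta)$ and $\int e_\zeta f$. One implication follows from dominated convergence. The other one follows from \eqref{equi}, by concentrating $\hat\phe$ near $\zeta$. Since $U(t)$ preserves bounded energy and $\Phi_t$ preserves area, property (1) shows that both kinds of profile are transported by $\Phi_t$. The statements about $\nu_N$ follow by taking $b=0$.

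It remains to treat the current. A direct calculation shows that, on $\mathcal H$, $J_N(h)=\frac12\Pi(h(X)P+Ph(X))\Pi$. Write $\psi=\psi_N(t)$. Since $\Vert P{\rm e}^{\pm i\xi X}\psi\Vert\leq C(1+|\xi|)$, Taylor's formula gives, for fixed $\xi$ and uniformly in $N$,
$$\int_0^1\la{\rm e}^{-is\e P}\psi,{\rm e}^{i\xi X}{\rm e}^{i(1-s)\e P}\psi\ra\,ds=\la\psi,{\rm e}^{i\xi X}\psi\ra+i\e\la\psi,J_N({\rm e}^{i\xi x})\psi\ra+O(\e^2)\ .$$
By Lemma \ref{order}, the left hand side tends to $\int{\rm e}^{i(\xi x+\e p)}f_t$. Also $\int p^2f_t\leq\liminf\Vert P\psi\Vert^2<\infty$. Letting $N\to\infty$ and then $\e\to0$, we obtain $\la\psi,J_N({\rm e}^{i\xi x})\psi\ra\to\int p\,{\rm e}^{i\xi x}f_t$. These quantities are bounded by $\Vert P\psi\Vert$, so we may integrate against $\hat h(\xi)$. \qed

\section{Proof of Theorem \ref{ground} for a gas at rest}\label{rest}

Here we show that $\Omega_N$ has profile $(2\pi g)^{-1}{\bf 1}_{|p|<\kappa(x)}$, where $\kappa=\pi g\rho_0$. Notice that $\rho_0$ is H\"older continuous and compactly supported. For any function $k$ with these two properties, the function
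$$\mathcal Tk(x)={\rm p.v.}\int_\R\frac{k(y)}{x-y}\,dy$$
is continuous and vanishes at infinity, and $\int k(y)(w-y)^{-1}dy$ has the boundary values $\mathcal Tk\mp i\pi k$ as $\im w\to0^\pm$. If $k$ is real, the imaginary part of the identity $\int(\mathcal Tk-i\pi k)^3=0$ reads
\begin{equation}\label{cube}
\int k\,(\mathcal Tk)^2=\frac{\pi^2}3\int k^3\ .
\end{equation}
If $\psi\in\mathcal H\cap\mathcal D$ and if $h$ is smooth and bounded with bounded derivatives, the definition of $P$ gives
\begin{equation}\label{Ph}
[P,h(X)]\psi=-i\Big(g\int\frac{h(x_1)-h(y)}{x_1-y}\,d\nu_N(y)+\hbar(1-g)h'(x_1)\Big)\psi\ .
\end{equation}
Let $\Vert\psi\Vert=1$, and let $\E$ denote the expectation in the state $\psi$. For real $h$, we infer
\begin{multline}\label{square}
\Vert P\psi\Vert^2=\Vert(P-ih(X))\psi\Vert^2\\
+\E\Big(g\iint\frac{h(x)-h(y)}{x-y}\,d\nu_N(x)\,d\nu_N(y)-\int h^2d\nu_N\Big)+O(\hbar)\ .
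\end{multline}
The supremum over $h$ of the expression under $\E$ is, up to a constant factor, Voiculescu's free Fisher information \cite{Vo93}. This suggests the following lemma.

\begin{lemma}\label{TF}
In the state $\Omega_N$, the measure $\nu_N$ converges weakly to $\rho_0\,dx$ in probability. The sequence $\Omega_N$ has bounded energy and, for every $h\in C_c^\infty(\R)$,
\begin{equation}\label{limitP}
\Vert P\,h(X)\Omega_N-ig\,\mathcal T(h\rho_0)(X)\,\Omega_N\Vert\to0\ .
\end{equation}
\end{lemma}
\begin{proof}
The ground state energy per particle is $e_N=\frac12\Vert P\Omega_N\Vert^2+\E\int V_0\,d\nu_N$. On probability measures, set
$$\mathcal E(\rho\,dx)=\frac{\pi^2g^2}6\int\rho^3+\int V_0\rho\ ,$$
and $\mathcal E(\nu)=+\infty$ if $\nu$ has no density in $L^3$. The unique minimizer of this strictly convex functional is $\rho_0\,dx$.

\emph{Upper bound.} Let $\rho\in C_c^\infty(\R)$ be a probability density. Set $\Theta=g\log|\cdot|*\rho+\chi$, where $\chi\geq0$ is smooth, vanishes near the support of $\rho$, and equals $x^2$ near infinity. Let $\phi_N\in\Sc$ be the unit vector proportional to ${\rm e}^{-\sum_j\Theta(x_j)/\hbar}$. In this state, the law of the positions is proportional to
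$$\prod_{j<k}|x_j-x_k|^{2g}\,{\rm e}^{-2N\sum_j\Theta(x_j)}\,dx\ .$$
By \cite[Theorem 2.6.1]{AGZ}, $\nu_N$ converges in probability to the unique minimizer of $2\int\Theta\,d\nu-g\iint\log|x-y|\,d\nu\,d\nu$. This minimizer is $\rho\,dx$, because $\Theta-g\log|\cdot|*\rho$ is nonnegative and vanishes on the support of $\rho$.

We have $P\phi_N=i\Theta'(x_1)\phi_N$. As $\phi_N\in\Sc$, formula \eqref{Ph} applies with $h=x^3$ and yields $\E\,x_1^3\Theta'(x_1)\leq C\,\E\,x_1^2$, so that $\E\,x_1^4$ is bounded. Therefore the energy per particle of $\phi_N$ tends to $\int(\frac12\Theta'^2+V_0)\rho$, which is $\mathcal E(\rho\,dx)$ by \eqref{cube}. Taking for $\rho$ mollifications of $\rho_0$, we conclude that $\limsup e_N\leq\mathcal E(\rho_0\,dx)$. In particular, $\Omega_N$ has bounded energy.

\emph{Lower bound.} Given $\e>0$, we choose in \eqref{square}
$$h(x)=g\int\frac{x-y}{(x-y)^2+\e^2}\,d\nu_N(y)\ .$$
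This function depends on the configuration, but only through $\nu_N$, which is invariant under the $s_{1k}$. Hence \eqref{square} remains valid, with a remainder $O(\hbar\e^{-2})$. The expression under $\E$ becomes
$$g^2\iiint\frac{\e^2-2(x-z)(y-z)}{((x-z)^2+\e^2)((y-z)^2+\e^2)}\,d\nu_N(x)\,d\nu_N(y)\,d\nu_N(z)\ .$$
If $\alpha+\beta+\gamma=0$, the cyclic sum of $(\e^2+2\alpha\beta)(\gamma^2+\e^2)$ equals $3\e^4$. After symmetrization, the above quantity is thus $g^2\Lambda_\e(\nu_N)$, where
$$\Lambda_\e(\nu)=\iiint\frac{\e^4\,d\nu(x)\,d\nu(y)\,d\nu(z)}{((x-y)^2+\e^2)((y-z)^2+\e^2)((z-x)^2+\e^2)}\ .$$
By the semigroup property of Poisson kernels, the integral of this kernel with respect to $dy\,dz$ is $\pi^2/3$. Hence $\Lambda_\e(\rho\,dx)\to\frac{\pi^2}3\int\rho^3$ as $\e\to0$, for every $\rho\in L^3$. Moreover,
$$\Lambda_\e(\nu)\geq\frac1{8\e^2}\sum_{k\in\mathbb Z}\nu\big([k\e,(k+1)\e[\big)^3\ ,$$
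which tends to $+\infty$ if $\nu$ has no density in $L^3$.

The laws of $\nu_N$ in the states $\Omega_N$ are tight. Let the random measure $\nu$ be a limit in law along a subsequence. Since $\Lambda_\e$ is bounded and continuous, we have along this subsequence
$$\liminf e_N\geq\E\Big(\frac{g^2}2\Lambda_\e(\nu)+\int V_0\,d\nu\Big)\ .$$
By Fatou's lemma and the upper bound, $\E\,\mathcal E(\nu)\leq\mathcal E(\rho_0\,dx)$. So $\nu=\rho_0\,dx$ almost surely, which is the first claim. The upper bound now also gives
$$\limsup\Vert P\Omega_N\Vert^2\leq\frac{\pi^2g^2}3\int\rho_0^3=g^2\int\rho_0(\mathcal T\rho_0)^2\ .$$

\emph{Conclusion.} We come back to \eqref{square} with a fixed real $h\in C_c^\infty(\R)$. The double integral tends to $2\int h\rho_0\mathcal T\rho_0$, so that
$$\limsup\Vert(P-ih(X))\Omega_N\Vert^2\leq\int(h-g\mathcal T\rho_0)^2\rho_0\ .$$
Approximating $g\mathcal T\rho_0$ uniformly by such functions, we get $\Vert(P-ig\mathcal T\rho_0(X))\Omega_N\Vert\to0$. Finally, for any $h\in C_c^\infty(\R)$, the integral in \eqref{Ph} is bounded and converges in probability, uniformly in $x_1$, to $(h\mathcal T\rho_0-\mathcal T(h\rho_0))(x_1)$. This proves \eqref{limitP}.
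\end{proof}

According to \eqref{limitP}, the limit of $aX+P$ is the singular integral operator
$$\mathsf Lh=axh+ig\,\mathcal T(h\rho_0)\ .$$
It is bounded on $L^2(\rho_0\,dx)$, since $\rho_0$ is bounded with compact support. It plays the role of the operator $G+2tT_{u_0}$ in \cite{G23}. We compute its resolvent by the classical factorization method of Carleman.

\begin{lemma}\label{carleman}
For $a\in\R$ and $z\in\C\setminus\R$, there is $h_*\in L^2(\rho_0\,dx)$ such that $(\mathsf L-z)h_*=1$ and
$$\int h_*\rho_0\,dx=\frac1{2\pi g}\iint_{|p|<\kappa(x)}\frac{dx\,dp}{ax+p-z}\ .$$
\end{lemma}
\begin{proof}
Set
$$k(x)=\int_{-\kappa(x)}^{\kappa(x)}\frac{dp}{ax+p-z}\ ,\qquad\mathsf G(w)=\exp\Big(\frac1{2i\pi}\int_\R\frac{k(y)}{w-y}\,dy\Big)\ .$$
Since $k$ is H\"older continuous with compact support, $\mathsf G$ has H\"older continuous boundary values $\mathsf G_\pm$ on the real line, and
$$\frac{\mathsf G_+}{\mathsf G_-}={\rm e}^{-k}=\frac{ax-\kappa-z}{ax+\kappa-z}\ .$$
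We may therefore define $h_*$ by $\mathsf G_\pm=(ax\mp\kappa-z)h_*$. Then $\mathsf G_+-\mathsf G_-=-2\pi g\rho_0h_*$ and $\mathsf G(\infty)=1$, so that, by Liouville's theorem,
$$\mathsf G(w)=1-ig\int_\R\frac{h_*(y)\rho_0(y)}{w-y}\,dy\ .$$
The half sum of the boundary values gives $(ax-z)h_*=1-ig\mathcal T(h_*\rho_0)$. Comparing the coefficients of $1/w$ in the two expressions of $\mathsf G$ gives the value of $\int h_*\rho_0$.
\end{proof}

We can now pass to the limit in the resolvent. If $k$ is bounded and continuous, Lemma \ref{TF} implies
$$\Vert k(X)\Omega_N\Vert\to\Vert k\Vert_{L^2(\rho_0dx)}\ ,\qquad\Big\Vert\Pi k(X)\Omega_N-\Big(\int k\rho_0\Big)\Omega_N\Big\Vert\to0\ .$$
In view of \eqref{limitP}, we infer, for $h\in C_c^\infty(\R)$,
$$\limsup\Vert(aX+P-z)^{-1}\Omega_N-h(X)\Omega_N\Vert\leq\frac{\Vert(\mathsf L-z)h-1\Vert_{L^2(\rho_0dx)}}{|\im z|}\ .$$
We apply $\Pi$ and let $h$ tend to $h_*$ in $L^2(\rho_0\,dx)$. By Lemma \ref{carleman},
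$$\Big\Vert\Pi\,k(aX+P)\,\Omega_N-\Big(\frac1{2\pi g}\iint_{|p|<\kappa(x)}k(ax+p)\,dx\,dp\Big)\Omega_N\Big\Vert\to0$$
for $k(y)=(y-z)^{-1}$. These functions span a dense subspace of $C_0(\R)$, and $\Vert(aX+P)\Omega_N\Vert$ is bounded, so the same holds for every bounded continuous $k$. The choice $k(y)={\rm e}^{iby}$ gives the required behaviour of $F_N(\zeta)\Omega_N$ for $b\neq0$. The case $b=0$ is contained in Lemma \ref{TF}.

\section{Proof of Theorem \ref{ground} and of the validity of the Euler equations}\label{after}

The factor ${\rm e}^{i\sum_j\theta(x_j)/\hbar}$ is the propagator at time $1$ of the elementary Hamiltonian $-\theta(x)$, whose flow maps $(x,p)$ to $(x,p+u_0(x))$. By section \ref{rest} and Corollary \ref{hydro} applied twice, $\psi_N(t)$ has profile $f_t=(2\pi g)^{-1}{\bf 1}_{\Phi_t(\Sigma)}$.

If $\mu$ is a regular value of $V_0$, then $\Phi_t(\partial\Sigma)$ is a finite union of disjoint smooth closed curves. Let $K_t$ be the set of critical values of the function $x$ on these curves. It is compact, and negligible by Sard's theorem. If $x\notin K_t$, the vertical line above $x$ meets the curves transversally. Its intersection with the bounded set $\Phi_t(\Sigma)$ is then a finite union of intervals $]p_{2k-1},p_{2k}[$, and \eqref{somalt} follows. This completes the proof of Theorem \ref{ground}.

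\medskip
Let us turn to Corollary \ref{coreuler}. The first two moments of the Liouville equation are
$$\partial_t\rho+\partial_xj=0\ ,\qquad\partial_tj+\partial_x\Big(\frac{j^2}\rho+\frac{\pi^2g^2}3\rho^3+d\Big)=-\rho V'\ ,$$
where
$$d=\int_\R\Big(p-\frac j\rho\Big)^2f_t\,dp-\frac{\pi^2g^2}3\rho^3\ ,$$
and where $j/\rho$ is set to $0$ if $\rho=0$. Among sets of given measure, intervals are the only minimizers of the variance. Hence $d=0$ if $\ell\leq1$, and $d>0$ if $\ell\geq2$. The system \eqref{euler} holds on $I\times\R$ if and only if $\partial_xd=0$ there. Since $d$ has compact support in $x$, this means that $d=0$ almost everywhere, which is the first claim.

At $t=0$, the components of $\partial\Sigma$ have disjoint projections on the $x$ axis. On each of them, the function $x$ has exactly two critical points, which are nondegenerate. These properties persist for small $|t|$, and they imply $\ell\leq1$. Corollary \ref{coreuler} is proved.

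\medskip
We also check \eqref{ZD}, which is obvious for $t=0$. If $V=0$ and $h\in C_c^\infty(\R)$,
$$2\pi g\,t\int_\R\rho(t,x)h'(x)\,dx=\int_\R\big(h(y+tv_+(y))-h(y+tv_-(y))\big)\,dy\ .$$
According to \cite[section 4]{G23}, every real $u\in L^2(\R)\cap L^\infty(\R)$ satisfies
$$t\int_\R ZD[u](t/2,x)\,h'(x)\,dx=\int_\R\big(h(y+tu(y))-h(y)\big)\,dy\ .$$
For $t\neq0$, the two sides of \eqref{ZD} are thus $L^2$ functions with the same derivative, and they coincide.

\section{The case of a harmonic trap and the Gaussian fluctuations}\label{fluct}

Let $\mathcal G$ be the set of finite products of propagators of elementary Hamiltonians, the Hamiltonians and the times being independent of $N$. To such a product $W$ we associate the composition $\Phi_W$ of the corresponding flows. By Corollary \ref{hydro}, $W$ transports profiles by $\Phi_W$. We call \emph{linear statistic} an operator
$$\mathcal A=W^*\sum_jh(x_j)\,W\ ,\qquad W\in\mathcal G\ ,\quad h\in\Sc(\R)\ \hbox{real}\ ,$$
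and we call $\alpha=h\circ x\circ\Phi_W$ its symbol. The norm of $\mathcal A$ is of order $N$. However, the commutator of two linear statistics is bounded and is asymptotically a scalar.

\begin{lemma}\label{ccr}
Let $\mathcal A,\mathcal B$ be linear statistics with symbols $\alpha,\beta$. Then
\begin{equation}\label{small}
\Vert[\mathcal A,X]\Vert+\Vert[\mathcal A,P]\Vert\leq C\hbar\ ,\qquad\Vert[\mathcal A,\mathcal B]\Vert_{\mathcal H\to\mathcal H}\leq C\ ,
\end{equation}
uniformly if the times involved stay bounded. If $\psi_N$ has a compactly supported profile $f$, then
$$\Big\Vert i[\mathcal A,\mathcal B]\psi_N-\Big(\int\{\alpha,\beta\}f\Big)\psi_N\Big\Vert\to0\ .$$
\end{lemma}
\begin{proof}
Set $\delta=\frac i\hbar[\mathcal A,\,\cdot\,]$, and notice that $\mathcal A$ preserves $\mathcal D$. If $Y$ is selfadjoint with core $\mathcal D\cap\mathcal K$ and if $\delta Y$ is bounded, then
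$$\delta\,{\rm e}^{i\xi Y}=i\xi\int_0^1{\rm e}^{ir\xi Y}\,(\delta Y)\,{\rm e}^{i(1-r)\xi Y}\,dr\ .$$
Consequently, for $k\in\Sc(\R)$,
\begin{equation}\label{chain}
\Vert\delta k(Y)\Vert\leq C\Vert\delta Y\Vert\ ,\qquad\Vert\delta^2k(Y)\Vert\leq C\big(\Vert\delta^2Y\Vert+\Vert\delta Y\Vert^2\big)\ .
\end{equation}
We claim that, for every linear statistic, $\delta X,\delta P,\delta^2X,\delta^2P$ are bounded uniformly in $N$. If $W$ is the identity, then $\delta P=-h'(X)$ and the three other operators vanish. Assume the claim for $\mathcal A$, and let $U(t)$ be the propagator of an elementary Hamiltonian. For fixed $N$, \eqref{duhamel} shows that $\delta Z(t)$ and $\delta^2Z(t)$ are bounded operators, locally uniformly in $t$. Applying $\delta$ and then $\delta^2$ to \eqref{duhamel}, and using \eqref{chain} and Gronwall's lemma, we obtain bounds independent of $N$. This is the claim for $U(t)\mathcal AU(t)^*$. The claim follows by induction, and with it the first part of \eqref{small}.

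Write $\mathcal B=W_1^*\sum_jk(x_j)W_1$ and consider, on $\mathcal H$,
$$B(\tau)=\frac1N\,{\rm e}^{i\tau\mathcal A/\hbar}\,\mathcal B\,{\rm e}^{-i\tau\mathcal A/\hbar}\ ,\qquad B'(0)=i[\mathcal A,\mathcal B]\ .$$
We have $\mathcal B/N=W_1^*\Pi k(X)\Pi W_1$ on $\mathcal H$. By \eqref{chain} and the claim for the linear statistic $W_1\mathcal AW_1^*$, we get $\Vert B'(\tau)\Vert+\Vert B''(\tau)\Vert\leq C$. This gives the second part of \eqref{small}, and
$$\Big\Vert i[\mathcal A,\mathcal B]-\frac{B(\tau)-B(0)}\tau\Big\Vert\leq C|\tau|\ .$$
For fixed $\tau$, the operator ${\rm e}^{-i\tau\mathcal A/\hbar}=W^*{\rm e}^{-i\tau\sum_jh(x_j)/\hbar}W$ belongs to $\mathcal G$. Since $\Phi_W$ is symplectic, the associated map is the Hamiltonian flow $\Psi_\tau$ of $\alpha$. Therefore
$$\Big\Vert B(\tau)\psi_N-\Big(\int(\beta\circ\Psi_\tau)f\Big)\psi_N\Big\Vert\to0\ .$$
We conclude by letting $N\to\infty$, then $\tau\to0$.
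\end{proof}

We now prove Theorem \ref{clt}. The ground state $\Omega=\Omega_N$ is proportional to ${\rm e}^{-|x|^2/2\hbar}$, so that $(X+iP)\Omega=0$. By section \ref{rest}, its profile is $f=(2\pi g)^{-1}{\bf 1}_{x^2+p^2<2g}$. For a smooth function $\alpha$ on $\R^2$, write $\tilde\alpha(\vartheta)=\alpha(\sqrt{2g}\cos\vartheta,-\sqrt{2g}\sin\vartheta)$. By Stokes' formula,
\begin{equation}\label{stokes}
\int\{\alpha,\beta\}f=\frac1{2\pi g}\int_0^{2\pi}\tilde\alpha(\vartheta)\,\tilde\beta'(\vartheta)\,d\vartheta\ .
\end{equation}
Let $\mathcal A$ be the linear statistic defined by $h$ and $W=U_N^V(t){\rm e}^{i\sum_j\theta(x_j)/\hbar}$. Its symbol satisfies $\tilde\alpha=h\circ\gamma_t$. With $\mathcal A^\circ=\mathcal A-\la\Omega,\mathcal A\Omega\ra$, the characteristic function that we must study is
$$\chi_N(s)=\la\Omega,{\rm e}^{is\mathcal A^\circ}\Omega\ra\ .$$
The spectrum of $\mathcal N=(H_N^{x^2/2}-E_N)/\hbar$ consists of nonnegative integers, and its kernel is $\C\Omega$. Set
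$$\mathcal A(\vartheta)={\rm e}^{i\vartheta\mathcal N}\mathcal A\,{\rm e}^{-i\vartheta\mathcal N}\ ,\qquad\mathcal A_n=\frac1{2\pi}\int_0^{2\pi}{\rm e}^{-in\vartheta}\mathcal A(\vartheta)\,d\vartheta\ .$$
Then $\mathcal A_n^*=\mathcal A_{-n}$, and $\mathcal A_n\Omega$ is the component of $\mathcal A\Omega$ in $\ker(\mathcal N-n)$. In particular, $\mathcal A_{-n}\Omega=0$ for $n\geq1$, and $\mathcal A^\circ\Omega=\sum_{n\geq1}\mathcal A_n\Omega$.

By \eqref{comm}, the quadratic forms $\la\psi,\mathcal N\psi\ra$ and $\frac1{2\hbar^2}\Vert(X+iP)\psi\Vert^2$ differ on $\mathcal H\cap\mathcal D$ by a multiple of $\Vert\psi\Vert^2$. Both vanish at $\Omega$, so they are equal. From \eqref{small}, we obtain
\begin{equation}\label{tail}
\sum_{n\geq1}n\Vert\mathcal A_n\Omega\Vert^2=\frac1{2\hbar^2}\Vert[X+iP,\mathcal A]\Omega\Vert^2\leq C\ .
\end{equation}
Hence $\chi_N'$ is uniformly bounded and, for every integer $K\geq1$,
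\begin{align*}
\chi_N'(s)&=i\la\mathcal A^\circ\Omega,{\rm e}^{is\mathcal A^\circ}\Omega\ra=i\sum_{n=1}^K\la\Omega,[\mathcal A_{-n},{\rm e}^{is\mathcal A^\circ}]\Omega\ra+O(K^{-1/2})\\
&=-\sum_{n=1}^K\int_0^s\la\Omega,{\rm e}^{i(s-r)\mathcal A^\circ}\,[\mathcal A_{-n},\mathcal A]\,{\rm e}^{ir\mathcal A^\circ}\Omega\ra\,dr+O(K^{-1/2})\ ,
\end{align*}
where, by \eqref{tail}, the remainder is uniform in $N$ and $s$.

By \eqref{small}, conjugation by ${\rm e}^{ir\mathcal A}$ changes $X$, $P$ and $F_N(\zeta)$ by $O(\hbar)$, for fixed $r$ and $\zeta$. So $\psi_N={\rm e}^{ir\mathcal A^\circ}\Omega$ has the same profile $f$ as $\Omega$. Moreover, $\mathcal A(\vartheta)$ is a linear statistic, whose symbol restricts to $\tilde\alpha(\,\cdot+\vartheta)$ on the circle. We apply Lemma \ref{ccr} and \eqref{stokes} to $\mathcal A$ and $\mathcal A(\vartheta)$, and integrate against ${\rm e}^{in\vartheta}$. By dominated convergence,
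$$\Big\Vert[\mathcal A_{-n},\mathcal A]\psi_N-\frac ng|c_n|^2\,\psi_N\Big\Vert\to0\ .$$
We insert this in the expression of $\chi_N'$, and let $N\to\infty$, then $K\to\infty$. It follows that $\chi_N'(s)+\varsigma^2s\,\chi_N(s)$ tends to $0$ for every $s$, while staying locally bounded. Since $\chi_N(0)=1$, we conclude that $\chi_N(s)\to{\rm e}^{-\varsigma^2s^2/2}$. Theorem \ref{clt} follows from L\'evy's continuity theorem. \qed

\begin{thebibliography}{99}

\bibitem{ABW09} A.~G. Abanov, E.~Bettelheim, P.~Wiegmann, \emph{Integrable hydrodynamics of Calogero--Sutherland model: bidirectional Benjamin--Ono equation}, J. Phys. A 42 (2009), 135201.

\bibitem{AW05} A.~G. Abanov, P.~Wiegmann, \emph{Quantum hydrodynamics, the quantum Benjamin--Ono equation, and the Calogero model}, Phys. Rev. Lett. 95 (2005), 076402.

\bibitem{AN26} A.~Aggarwal, M.~Nicoletti, \emph{Hydrodynamic limit of the Toda lattice}, arXiv:2611.23805.

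\bibitem{AGZ} G.~Anderson, A.~Guionnet, O.~Zeitouni, \emph{An introduction to random matrices}, Cambridge University Press, 2010.

\bibitem{BCDF16} B.~Bertini, M.~Collura, J.~De Nardis, M.~Fagotti, \emph{Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents}, Phys. Rev. Lett. 117 (2016), 207201.

\bibitem{BAW06} E.~Bettelheim, A.~G. Abanov, P.~Wiegmann, \emph{Nonlinear quantum shock waves in fractional quantum Hall edge states}, Phys. Rev. Lett. 97 (2006), 246401.

\bibitem{BDS83} C.~Boldrighini, R.~L. Dobrushin, Yu.~M. Sukhov, \emph{One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. 31 (1983), 577--616.

\bibitem{Br84} Y.~Brenier, \emph{Averaged multivalued solutions for scalar conservation laws}, SIAM J. Numer. Anal. 21 (1984), 1013--1037.

\bibitem{BE26} V.~B. Bulchandani, F.~H.~L. Essler, \emph{Microscopically exact transport equation for the quantum Calogero model}, arXiv:2609.03018.

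\bibitem{BKMC21} V.~B. Bulchandani, M.~Kulkarni, J.~E. Moore, X.~Cao, \emph{Quasiparticle kinetic theory for Calogero models}, J. Phys. A 54 (2021), 474001.

\bibitem{Ca71} F.~Calogero, \emph{Solution of the one-dimensional $N$-body problems with quadratic and/or inversely quadratic pair potentials}, J. Math. Phys. 12 (1971), 419--436.

\bibitem{CDY16} O.~Castro-Alvaredo, B.~Doyon, T.~Yoshimura, \emph{Emergent hydrodynamics in integrable quantum systems out of equilibrium}, Phys. Rev. X 6 (2016), 041065.

\bibitem{DL} A.~Deleporte, G.~Lambert, \emph{Central limit theorem for smooth statistics of one-dimensional free fermions}, J. London Math. Soc. (2025).

\bibitem{DDKY17} B.~Doyon, J.~Dubail, R.~Konik, T.~Yoshimura, \emph{Large-scale description of interacting one-dimensional Bose gases: generalized hydrodynamics supersedes conventional hydrodynamics}, Phys. Rev. Lett. 119 (2017), 195301.

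\bibitem{DH} B.~Doyon, F.~H\"ubner, \emph{Towards an ab initio derivation of generalised hydrodynamics from a gas of interacting wave packets}, arXiv:2307.09307.

\bibitem{Du89} C.~F. Dunkl, \emph{Differential-difference operators associated to reflection groups}, Trans. Amer. Math. Soc. 311 (1989), 167--183.

\bibitem{G23} P.~G\'erard, \emph{The zero dispersion limit for the Benjamin--Ono equation on the line}, arXiv preprint, July 2023; C. R. Math. Acad. Sci. Paris 362 (2024).

\bibitem{Ha91} F.~D.~M. Haldane, \emph{``Fractional statistics'' in arbitrary dimensions: a generalization of the Pauli principle}, Phys. Rev. Lett. 67 (1991), 937--940.

\bibitem{HH73} J.~W. Helton, R.~Howe, \emph{Integral operators: commutators, traces, index and homology}, Lecture Notes in Math. 345, Springer, 1973, 141--209.

\bibitem{dJ93} M.~F.~E. de Jeu, \emph{The Dunkl transform}, Invent. Math. 113 (1993), 147--162.

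\bibitem{Jo98} K.~Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J. 91 (1998), 151--204.

\bibitem{KKS78} D.~Kazhdan, B.~Kostant, S.~Sternberg, \emph{Hamiltonian group actions and dynamical systems of Calogero type}, Comm. Pure Appl. Math. 31 (1978), 481--507.

\bibitem{NY03} B.~Nachtergaele, H.-T. Yau, \emph{Derivation of the Euler equations from quantum dynamics}, Comm. Math. Phys. 243 (2003), 485--540.

\bibitem{Pi68} J.~D. Pincus, \emph{Commutators and systems of singular integral equations. I}, Acta Math. 121 (1968), 219--249.

\bibitem{Po92} A.~P. Polychronakos, \emph{Exchange operator formalism for integrable systems of particles}, Phys. Rev. Lett. 69 (1992), 703--705.

\bibitem{Ro98} M.~R\"osler, \emph{Generalized Hermite polynomials and the heat equation for Dunkl operators}, Comm. Math. Phys. 192 (1998), 519--542.

\bibitem{RCDD20} P.~Ruggiero, P.~Calabrese, B.~Doyon, J.~Dubail, \emph{Quantum generalized hydrodynamics}, Phys. Rev. Lett. 124 (2020), 140603.

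\bibitem{SB95} D.~Sen, R.~K. Bhaduri, \emph{Thomas--Fermi method for particles obeying generalized exclusion statistics}, Phys. Rev. Lett. 74 (1995), 3912--3915.

\bibitem{Su71} B.~Sutherland, \emph{Quantum many-body problem in one dimension: ground state}, J. Math. Phys. 12 (1971), 246--250.

\bibitem{Vo93} D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, I}, Comm. Math. Phys. 155 (1993), 71--92.

\end{thebibliography}

\end{document}
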